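\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem*{theor}{Theorem}
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notata}{Notation and conventions}

\newcommand\ok{{\mathfrak{O}_K}}
\newcommand\gs{\mathfrak{S}}
\newcommand\gx{\mathfrak{X}}
\newcommand\z{\mathbb{Z}}
\newcommand\ph{\varphi}
\newcommand\si{\sigma}
\newcommand\te{\theta}
\newcommand\pa{\partial}
\DeclareMathOperator\id{id}
\DeclareMathOperator\cok{Coker}
\DeclareMathOperator\len{length}

\begin{document}
\title{Torsion crystalline representations: Raynaud's embedding theorem in
all weights, classification, and torsion \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
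Let $K$ be a complete discrete valuation field of mixed characteristic
with perfect residue field. By a theorem of Raynaud, every finite flat
commutative $p$-group scheme over $\ok$ is the kernel of an isogeny of
$p$-divisible groups. We prove the analogue for an arbitrary range of
Hodge--Tate weights: every torsion prismatic $F$-crystal of height
$\le r$ over $\ok$ is the cokernel of an isogeny of free $F$-crystals of
height $\le r$. The free $F$-crystal covering it is given by explicit
structure equations, and its rank is bounded independently of $K$.

This yields a classification of the torsion crystalline representations
with weights in $[0,r]$ for all $p$, $K$ and $r$. As an application, for
every smooth proper formal scheme $\gx$ over $\ok$ the group $H^i$ of the
geometric generic fibre with coefficients in $\z/p^n\z$ is a quotient of
two lattices in a crystalline representation with weights in $[0,i]$.
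\end{abstract}

\section*{Introduction}

In \cite{bo} Bondarko classified finite local flat commutative group
schemes over $\ok$ by describing the Cartier modules that they give. The
hard half of his proof presents an abstract module as a quotient of the
module of a formal group of finite height. That finite group schemes have
such presentations is the embedding theorem of Oort and Raynaud
(see \cite[Theorem 3.1.1]{bbm}).

In higher weights the role of finite flat group schemes is played by
\emph{torsion crystalline representations with weights in $[0,r]$}. These
are the quotients $\Lambda/\Lambda'$, where $\Lambda'\subset\Lambda$ are
Galois-stable lattices in a crystalline representation with Hodge--Tate
weights in $[0,r]$. The definition refers to an unspecified representation
of unbounded dimension, and one would like to replace it by a description
in terms of torsion modules. Such a description is known for $r=1$
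(see \cite{br}, \cite{ki}), and for absolutely unramified $K$ and
$r\le p-2$ (see \cite{fl}).

In general one can attach torsion modules to these representations
(see \cite{cl2}); the difficulty is to go back. Kisin and Liu lifted
torsion Breuil--Kisin modules to free ones
(see \cite{ki}, \cite[Proposition 2.3.2]{li}), but for $r>1$ the lifts need
not come from representations of the whole Galois group. Bhatt and Scholze
\cite{bs2} identified crystalline lattices with free prismatic
$F$-crystals, and proposed this as a first step towards a theory of
torsion crystalline representations. Min \cite{mi} used $F$-crystals to
construct crystalline deformation rings up to $p$-power torsion.

We prove that the embedding theorem holds in all weights. The definition
of an $F$-crystal of height $\le r$ is recalled in subsection \ref{cryst}.
It is a Breuil--Kisin module over $\gs=W[[u]]$, not necessarily free, with
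a prismatic descent datum. Let $t$ be the least positive integer such
that $p^t>r$.

\begin{theor}[A]
Let $M$ be an $F$-crystal of height $\le r$ that is generated over $\gs$
by $m$ elements. Then there is an exact sequence
$$0\to L'\to L\to M\to 0$$
of $F$-crystals of height $\le r$, in which $L$ and $L'$ are free and $L$
has rank $m(t+1)p^t$.
\end{theor}

We denote the \'etale realization by $T$. A torsion $F$-crystal $M$ of
height $\le r$ is called \emph{maximal} if a morphism from $M$ to a torsion
$F$-crystal of height $\le r$ is an isomorphism whenever its \'etale
realization is.

\begin{theor}[B]
I For a finite $\z_p[G_K]$-module $V$ of length $m$ over $\z_p$ the
following are equivalent.

(1) $V$ is torsion crystalline with weights in $[0,r]$.

(2) $V\cong T(M)$ for a torsion $F$-crystal $M$ of height $\le r$.

(3) $V$ is a quotient of a lattice in a crystalline representation of
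dimension $m(t+1)p^t$ with weights in $[0,r]$.

II The functor $T$ is an equivalence between maximal torsion $F$-crystals
of height $\le r$ and torsion crystalline representations with weights in
$[0,r]$.
\end{theor}

We point out three features of this classification.

1. There is no condition on $p$, on $r$, or on the ramification of $K$.

2. The range of weights is not enlarged in passing from $M$ to the lattice.

3. The dimension in (3) is linear in the length of $V$, and depends
neither on the ramification nor on the residue field of $K$.

Torsion $F$-crystals arise in geometry with no lattice attached to them.
So we get the following result.

\begin{theor}[C]
Let $\gx$ be a smooth proper $p$-adic formal scheme over $\ok$, with
geometric generic fibre $\gx_C$. For all $i\ge0$ and $n\ge1$ the module
$H^i_{\text{\'et}}(\gx_C,\z/p^n\z)$ is torsion crystalline with weights
in $[0,i]$.
\end{theor}

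For absolutely unramified $K$ and $i<p-1$ this goes back to Fontaine and
Messing \cite{fm}. Emerton and Gee \cite{eg} obtained results of this type
for $i=1$ and for irreducible subquotients, allowing semistable reduction.
The general question is recorded as open in the introduction of \cite{co},
even with semistable lattices in place of crystalline ones.

Section 1 describes crystals by means of operators $\te_k$, which play the
role of higher derivatives. On a Frobenius pull-back $\te_k$ is divisible
by the $k$-th power of the Eisenstein polynomial $E$. We introduce
\emph{strings}, which are analogues of cyclic vectors of differential
modules (or of opers). The basic observation is that Frobenius pull-back
turns $p$ strings of length $\ell$ into one string of length $p\ell$.

Section 2 contains the proof of Theorem A. The plan comes from Cartier
theory (see \cite[27.7]{ha} and \cite[\S2.3]{bo}): we write down equations
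satisfied by generators of $M$, and define a free object by the same
equations. For $r>1$ arbitrary equations would violate Griffiths
transversality. We choose equations built from strings. For these the
descent datum exists, as the fixed point of a contraction.

In sections 3 and 4 we deduce Theorems B and C. The first two sections use
only the elementary theory of $\delta$-rings and prismatic envelopes.

\begin{notata}
$K$ is a complete discrete valuation field of characteristic $0$ whose
residue field is perfect of characteristic $p$; the case $p=2$ is allowed.
$W$ is the ring of Witt vectors of the residue field, $K_0=W[1/p]$, $C$ is
a completed algebraic closure of $K$, and $G_K$ is the absolute Galois
group. The cyclotomic character has weight $-1$.

We put $\gs=W[[u]]$ and $J=(p,u)\subset\gs$. The Frobenius lift $\ph$ of
$\gs$ satisfies $\ph(u)=u^p$, and $\ph^*N=\gs\otimes_{\ph,\gs}N$. For a
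linear map $h$ we write $h^*$ for $\ph^*h$. The Eisenstein polynomial of a
fixed uniformizer of $K$ is $E=E(u)\in J$.

The integer $r\ge0$ is fixed, and $t$ is as above. For $a\in\z$ we put
$a^+=\max(a,0)$.
\end{notata}

\section{Prismatic crystals; strings}

\subsection{The ring $R$}

The prism $(\gs,(E))$ covers the final object of the absolute prismatic
topos of $\ok$. Its coproduct with itself is the prismatic envelope
$$R=\gs[v]\{X\}^\wedge,\qquad X=\frac{v-u}{E(u)},\qquad \ph(v)=v^p;$$
see \cite[Example 2.6]{bs2} and \cite[Proposition 3.13]{bs1}. The two maps
$p_1,p_2:\gs\to R$ are $c\mapsto c(u)$ and $c\mapsto c(v)$. Both are flat,
and we regard $R$ as an $\gs$-module via $p_1$. The ring $R$ is
$J$-adically complete, and $p_2(J)R=JR$. The element
$$U=E(v)/E(u)$$
is a unit of $R$.

Since $R$ is flat and complete, any lift $(g_k)$ of a basis of $R/JR$ is a
\emph{topological basis} of $R$. This means that for each finitely
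generated $\gs$-module $N$ the elements of $N\otimes R$ are uniquely written
as $\sum_k n_kg_k$ with $n_k\in N$, $n_k\to0$. Such an element lies in
$J^dN\otimes R$ if and only if all $n_k$ lie in $J^dN$.

For $k=\sum_j k_jp^j$ with $0\le k_j<p$ we put
$g_k=\prod_j\delta^j(X)^{k_j}$.

\begin{lem}\label{basis}
$R/uR$ is the $p$-adic completion of
$A=\bigoplus_{k\ge0}W\gamma_k\subset K_0[v]$, where
$\gamma_k=v^k/(p^kk!)$. The image of $g_k$ lies in $W^\times\gamma_k$.
In particular, $(g_k)$ is a topological basis of $R$, and
$R/uR\subset K_0[[v]]$.
\end{lem}
\begin{proof}
We have $E(0)\in pW^\times$. Prismatic envelopes commute with base change,
so $R/uR=W[v]\{v/p\}^\wedge$. For $k\ge1$ both $\ph(\gamma_k)$ and
$\gamma_k^p$ lie in $pA$. Hence $A$ is a $\delta$-subring of $K_0[v]$.

Let $q=p^j$ and $c\in W^\times$. Since $v_p((pq)!)=pv_p(q!)+1$, we have
$(c\gamma_q)^p/p\in W^\times\gamma_{pq}$, whereas
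$\ph(c\gamma_q)/p\in pW\gamma_{pq}$. So
$\delta(c\gamma_q)\in W^\times\gamma_{pq}$. By induction
$\delta^j(v/E(0))\in W^\times\gamma_{p^j}$. Also
$\prod_j\gamma_{p^j}^{k_j}\in W^\times\gamma_k$. Thus $A$ is generated by
$v/p$ as a $\delta$-algebra over $W[v]$, and all the assertions follow.
\end{proof}

\subsection{Crystals and $F$-crystals}\label{cryst}

\begin{defi}
1. A {\bf crystal} is a finitely generated $\gs$-module $N$ with an
isomorphism $\varepsilon:p_2^*N\to p_1^*N$ that satisfies the cocycle
condition. Linear maps compatible with $\varepsilon$ are called
{\bf horizontal}.

2. An {\bf $F$-crystal of height $\le r$} is a crystal $M$ without
$E$-torsion, together with an injective horizontal map $F:\ph^*M\to M$
whose cokernel is killed by $E^r$. It is called {\bf free} if $M$ is free
over $\gs$, and {\bf torsion} if $M$ is killed by a power of $p$.
\end{defi}

We record $\varepsilon$ by the additive map
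$$\rho:N\to N\otimes R,\qquad
\rho(x)=\varepsilon(x\otimes1)=\sum_{k\ge0}\te_k(x)g_k.$$
It satisfies $\rho(cx)=c(v)\rho(x)$ for $c\in\gs$. In particular,
$\te_k(J^dN)\subset J^dN$.

The coproduct of three copies of $\gs$ is
$R\mathbin{\widehat\otimes}_{p_2,\gs,p_1}R$. The elements $p_{23}(g_j)$ form
a topological basis of it over $p_{12}(R)$. Write
$p_{13}(g_k)=\sum_jp_{12}(c_{jk})p_{23}(g_j)$ with $c_{jk}\in R$. Comparing
the coefficients of $p_{23}(g_j)$ in the cocycle condition, we see that a
semilinear map $\rho$ defines a crystal if and only if
\begin{equation}\label{cocycle}
\te_0=\id,\qquad \rho(\te_jx)=\sum_{k\ge0}\te_k(x)c_{jk}
\quad(x\in N,\ j\ge0).
\end{equation}
(As usual, these conditions force $\varepsilon$ to be invertible.) We will
only use that the $c_{jk}$ do not depend on $N$.

The unit $U$ is a cocycle. So for $s\in\z$ the map $U^s\rho$ is again a
crystal structure on $N$. We write
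$$U^s\rho(x)=\sum_{k\ge0}\te^{(s)}_k(x)g_k.$$
If $N$ has no $E$-torsion, we extend $\rho$ semilinearly to $N[1/E]$. Then
each $E^{-s}N$ is a crystal, and
\begin{equation}\label{twist}
\te_k(E^sx)=E^s\te_k^{(s)}(x).
\end{equation}

\begin{lem}\label{span}
For $x\in N$ and $s\in\z$ the $\gs$-span of the $\te_k^{(s)}(x)$, $k\ge0$,
is a subcrystal of $N$.
\end{lem}
\begin{proof}
Denote the span by $N_0$. By (\ref{cocycle}) for $U^s\rho$ we have
$U^s\rho(N_0)\subset N_0\otimes R$, and $U$ is a unit.
\end{proof}

\subsection{Derivatives on a Frobenius pull-back}

Consider the $\delta$-ring
$$R'=\gs\otimes_{\ph,\gs,p_1}R\otimes_{p_2,\gs,\ph}\gs.$$
We denote the variables in the outer factors by $u$ and $v$, and put
$z^\ph=1\otimes z\otimes1$ for $z\in R$. We regard $R'$ as an $\gs$-module
via the left factor. Since $\gs$ is free over $\ph(\gs)$ on
$1,\dots,u^{p-1}$, the elements $v^ig_a^\ph$ ($0\le i<p$, $a\ge0$) form a
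topological basis of $R'$. There is a map of $\delta$-rings
$$\iota:R'\to R,\qquad c\otimes z\otimes c'\mapsto c(u)\ph(z)c'(v).$$

The next lemma is a concrete form of the Nygaard filtration
(cf. \cite[\S12]{bs1}; see \cite[\S2]{dl} for related computations).

\begin{lem}\label{nyg}
1. $R'$ has a topological basis $(g'_k)$ with $g'_0=1$ and
$\iota(g'_k)=E^kg_k$.

2. $\iota$ embeds $R'/uR'$ into $K_0[[v]]$. For $k=i+pa$, $0\le i<p$, the
images of $g'_k$ and of $v^ig_a^\ph$ both lie in $W^\times v^k/k!$.

3. For $k<pa$ the coefficient of $g'_k$ in any element of $g_a^\ph R'$ is
divisible by $u$.
\end{lem}
\begin{proof}
Put $Y_j=\delta^j(X)$. We have
$$\delta(E^{p^j}Y_j)=E^{p^{j+1}}Y_{j+1}+\delta(E^{p^j})\ph(Y_j).$$
Define $\beta_j\in R'$ by $\beta_0=v-u$ and
$\beta_{j+1}=\delta(\beta_j)-\delta(E^{p^j})Y_j^\ph$. By induction
$\iota(\beta_j)=E^{p^j}Y_j$. So $g'_k=\prod_j\beta_j^{k_j}$ satisfies
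$\iota(g'_k)=E^kg_k$.

By Lemma \ref{basis} the image of $v^ig_a^\ph$ in $K_0[[v]]$ is a unit
multiple of $v^k/(p^aa!)$, where $k=i+pa$. Hence it is a unit multiple of
$v^k/k!$. Distinct basis elements give distinct $k$, so $R'/uR'$ embeds
into $K_0[[v]]$. The image of $g'_k$ is a unit multiple of $p^k\gamma_k$,
which equals $v^k/k!$. This proves part 2.

So modulo $u$ the $g'_k$ agree up to units with a topological basis, which
gives part 1. Part 3 holds since $g_a^\ph R'$ maps into $v^{pa}K_0[[v]]$.
\end{proof}

Let $N$ be a crystal. The crystal structure of $\ph^*N$ is the composite
of $1\otimes\iota$ with the map
$$\rho':\ph^*N\to\ph^*N\otimes R',\qquad
\rho'(c\otimes x)=\sum_{a\ge0}(1\otimes\te_ax)\,c(v)g_a^\ph.$$
We define additive operators $\pa_k$ on $\ph^*N$ by
$\rho'(y)=\sum_k\pa_k(y)g'_k$. Then
\begin{equation}\label{div}
\pa_0=\id,\qquad \te_k=E^k\pa_k\quad\text{on }\ph^*N.
\end{equation}
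For any $s\in\z$ the definition of $\rho'$ can be rewritten as
\begin{equation}\label{pull}
\rho'(c\otimes x)=\sum_{a\ge0}(1\otimes\te^{(s)}_ax)\,c(v)(U^{-s}g_a)^\ph.
\end{equation}

\subsection{Strings}

\begin{defi}
Let $0\le s<\ell$. A {\bf string of type $(\ell,s)$} in a crystal is a
sequence $e_0,\dots,e_{\ell-1}$ such that
$$\te_k^{(s)}(e_0)=E^{(k-s)^+}e_k\quad\text{for }0\le k<\ell.$$
\end{defi}

\begin{lem}\label{merge}
Let $N$ be a crystal.

1. Let $(e_a)$ be a string of type $(\ell,s)$ in $N$, and let $c\in\gs$. For
$k<p\ell$ the element $\pa_k(c\otimes e_0)$ lies in the span of the
$1\otimes e_a$ modulo $u\ph^*N$.

2. Let $(e_{i,a})_{a<\ell}$, $0\le i<p$, be $p$ strings of type
$(\ell,\ell-1)$ in $N$. Put $x=\sum_iu^i\otimes e_{i,0}$. Modulo $u\ph^*N$
the elements $\pa_kx$, $k<p\ell$, are obtained from the elements
$1\otimes e_{i,a}$ by an invertible matrix.
\end{lem}
\begin{proof}
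We use (\ref{pull}). By part 3 of Lemma \ref{nyg}, the terms with
$a\ge\ell$ contribute multiples of $u$ to $\pa_k$ for $k<p\ell$. This proves
part 1.

In part 2 the remaining terms are
$$(U^{1-\ell})^\ph\sum_{i<p,\ a<\ell}(1\otimes e_{i,a})\,v^ig_a^\ph.$$
The image of $(U^{1-\ell})^\ph$ in $K_0[[v]]$ has constant term $1$. Order
the pairs $(i,a)$ by $i+pa$. By part 2 of Lemma \ref{nyg} the matrix in
question is triangular with units on the diagonal.
\end{proof}

\begin{lem}\label{modif}
Let $N$ be a free crystal. Suppose we are given finitely many elements
$x_\si\in\ph^*N$ and integers $0\le s_\si<\ell_\si$, such that the
$\pa_kx_\si$, $k<\ell_\si$, form a basis of $\ph^*N$. Let
$N^+\subset\ph^*N[1/E]$ be the free module with basis
$$e_{\si,k}=E^{-(s_\si-k)^+}\pa_kx_\si,\qquad k<\ell_\si.$$
Then $N^+$ is a crystal containing $\ph^*N$, and
\begin{equation}\label{new}
\te_k^{(s_\si)}(e_{\si,0})=E^{k-s_\si}\pa_kx_\si\quad\text{for all }k\ge0.
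\end{equation}
In particular, $(e_{\si,k})_k$ is a string of type $(\ell_\si,s_\si)$.
\end{lem}
\begin{proof}
Formula (\ref{new}) follows from (\ref{twist}) and (\ref{div}). Its right
side is $e_{\si,k}$ for $k\le s_\si$, and lies in $\ph^*N$ for $k\ge s_\si$.
Hence $N^+$ is the sum of $\ph^*N$ and of the spans of the elements
(\ref{new}). These spans are subcrystals by Lemma \ref{span}.
\end{proof}

\begin{lem}\label{block}
For $j\ge0$ and $0\le s<p^j$ there is a free crystal with a basis that is a
string of type $(p^j,s)$.
\end{lem}
\begin{proof}
For $j=0$ take the trivial crystal $\gs$. For $j>0$ let $N$ be the sum of
$p$ copies of such a crystal of type $(p^{j-1},p^{j-1}-1)$, and take $x$ as
in part 2 of Lemma \ref{merge}. By Nakayama's lemma the $\pa_kx$, $k<p^j$,
form a basis of $\ph^*N$. Now apply Lemma \ref{modif}.
\end{proof}

\section{The main resolution theorem}

\subsection{Formulation}

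Fix $m\ge1$. Let $\Sigma$ be the disjoint union of sets
$\Sigma_0,\dots,\Sigma_t$, where $\Sigma_j$ has $mp^{t-j}$ elements. For
$\si\in\Sigma_j$ we put
$$\ell_\si=p^j,\qquad
s_\si=\begin{cases}p^j-1&\text{if }j<t,\\ r&\text{if }j=t.\end{cases}$$
By the choice of $t$ we have $s_\si<\ell_\si$ and $s_\si\le r$.

Let $L_j$ be the free $\gs$-module with basis $e_{\si,k}$, where
$\si\in\Sigma_j$ and $0\le k<\ell_\si$. It has rank $mp^t$. We put
$$L=L_0\oplus\dots\oplus L_t,\qquad e_\si=e_{\si,0},\qquad
P=\bigoplus_{\tau\in\Sigma_t}\gs e_\tau\subset L_t.$$
For $1\le j\le t$ fix a bijection
$\Sigma_j\times\{0,\dots,p-1\}\to\Sigma_{j-1}$, written
$(\si,i)\mapsto\si i$. Fix also a bijection $\si\mapsto y_\si$ from
$\Sigma_0$ onto the given basis of $L_t$.

A \emph{system of structure constants} is an arbitrary family
$z=(z_\si)$ of elements of $\ph^*P$, indexed by $\Sigma\setminus\Sigma_0$.
Given $z$, we define $x_\si\in\ph^*L$ by
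$$x_\si=1\otimes y_\si\quad(\si\in\Sigma_0),\qquad
x_\si=z_\si+\sum_{i=0}^{p-1}u^i\otimes e_{\si i}\quad(\si\notin\Sigma_0).$$
We call a crystal structure $\rho$ on $L$ \emph{admissible} if each
$(e_{\si,k})_k$ is a string of type $(\ell_\si,s_\si)$.

\begin{theo}\label{main}
I For every $z$ there is a unique $F$-crystal $L(z)=(L,\rho,F)$ of height
$\le r$ such that $\rho$ is admissible and
\begin{equation}\label{struct}
F(x_\si)=E^{s_\si}e_\si\quad\text{for all }\si\in\Sigma.
\end{equation}

II Every $F$-crystal of height $\le r$ that is generated over $\gs$ by $m$
elements is a quotient of $L(z)$ for some $z$.
\end{theo}

In part II the submodule $P$ will map onto the given $F$-crystal. The
summands $L_0,\dots,L_{t-1}$ serve to assemble the basis vectors of $L_t$,
in $t$ steps, into new strings of length $p^t$.

\subsection{An operator on admissible structures}

Fix $z$, and let $\rho$ be admissible.

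\begin{lem}\label{indep}
The elements $\pa_kx_\si$, $\si\in\Sigma$, $k<\ell_\si$, form a basis of
$\ph^*L$.
\end{lem}
\begin{proof}
Those with $\si\in\Sigma_0$ form a basis of $\ph^*L_t$. For $j\ge1$ and
$\si\in\Sigma_j$ we work modulo $\ph^*L_t+u\ph^*L$. By part 1 of Lemma
\ref{merge} the terms $z_\si$ contribute nothing. By part 2 of that lemma
the $\pa_kx_\si$, $\si\in\Sigma_j$, then give a basis of
$\ph^*L_{j-1}/u\ph^*L_{j-1}$. Nakayama's lemma finishes the proof.
\end{proof}

So we can define a linear map
\begin{equation}\label{frob}
F_\rho:\ph^*L\to L,\qquad
F_\rho(\pa_kx_\si)=E^{(s_\si-k)^+}e_{\si,k}\quad(k<\ell_\si).
\end{equation}
It is injective, and its cokernel is killed by $E^r$. After inverting $E$
it identifies the crystal $L^+$ of Lemma \ref{modif} with the module $L$.
We denote the resulting crystal structure on $L$ by $\Phi(\rho)$. It is
admissible, and it is the only crystal structure on $L$ for which
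$$F_\rho:\ph^*(L,\rho)\to(L,\Phi(\rho))$$
is horizontal.

\subsection{The main estimate}

Let $h$ be a linear map from $L$ to a crystal $N$. We say that $h$
\emph{respects strings} if each $(he_{\si,k})_k$ is a string of type
$(\ell_\si,s_\si)$. Given a crystal structure $\rho$ on $L$, we say that $h$
is \emph{horizontal modulo $J^d$ at $x\in L$} if
$$\rho_N(hx)-(h\otimes1)\rho(x)\in J^dN\otimes R.$$
For any fixed $s$ this is equivalent to
$\te^{(s)}_khx\equiv h\te^{(s)}_kx\bmod J^dN$ for all $k$. The elements $x$
with this property form a submodule. If it is all of $L$, we say that $h$
is horizontal modulo $J^d$.

The following lemma will be used both to construct $L(z)$ and to map it to
other $F$-crystals.

\begin{lem}\label{key}
Let $N$, $N'$ be crystals, where $N'$ has no $E$-torsion, and let
$G:\ph^*N\to N'$ be horizontal. Let $h:L\to N$ and $h':L\to N'$ be linear
maps such that
\begin{equation}\label{rel}
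E^{(s_\si-k)^+}h'(e_{\si,k})=G\pa_k(h^*x_\si)
\qquad(\si\in\Sigma,\ k<\ell_\si).
\end{equation}

1. The map $h'$ respects strings.

2. Let $\rho$ be admissible and $d\ge0$. Suppose that $h$ respects strings
and is horizontal modulo $J^d$ for $\rho$. Then
$h'F_\rho\equiv Gh^*\bmod J^{d+1}N'$, and $h'$ is horizontal modulo
$J^{d+1}$ for $\Phi(\rho)$.
\end{lem}
\begin{proof}
When $\si$ is fixed we write $s=s_\si$ and $\ell=\ell_\si$.

1. For $k=0$ relation (\ref{rel}) says that $E^sh'(e_\si)=G(h^*x_\si)$.
Apply $\te_k$ and use (\ref{twist}) and (\ref{div}). This gives
\begin{equation}\label{top}
\te_k^{(s)}(h'e_\si)=E^{k-s}G\pa_k(h^*x_\si)\quad\text{for all }k\ge0.
\end{equation}
For $k<\ell$ the right side equals $E^{(k-s)^+}h'(e_{\si,k})$ by
(\ref{rel}).

2. \emph{Step 1.} We compare derivatives in $\ph^*L$ and in $\ph^*N$. Since
$\ph(J)\subset J$, the definition of $\pa_k$ gives
\begin{equation}\label{weak}
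\pa_k(h^*y)\equiv h^*(\pa_ky)\bmod J^d\ph^*N\qquad(y\in\ph^*L,\ k\ge0).
\end{equation}
We claim that for the elements $x_\si$ there is a gain:
\begin{equation}\label{strong}
\pa_k(h^*x_\si)\equiv h^*(\pa_kx_\si)\bmod J^{d+1}\ph^*N\qquad(k<\ell_\si).
\end{equation}

For $\tau\in\Sigma$ put
$n_a=\te_a^{(s_\tau)}(he_\tau)-h\te_a^{(s_\tau)}(e_\tau)\in J^dN$. As $\rho$ is
admissible and $h$ respects strings, $n_a=0$ for $a<\ell_\tau$. Let
$y=c\otimes e_\tau$ with $c\in\gs$. By (\ref{pull}),
$$\rho'(h^*y)-(h^*\otimes1)\rho'(y)
=\sum_{a\ge\ell_\tau}(1\otimes n_a)\,c(v)(U^{-s_\tau}g_a)^\ph.$$
By part 3 of Lemma \ref{nyg}, for $k<p\ell_\tau$ the coefficient of $g'_k$
in this sum lies in $uJ^d\ph^*N$. If $\si\notin\Sigma_0$, then $x_\si$ is a
sum of such elements $y$ with $p\ell_\tau\ge\ell_\si$, and (\ref{strong})
follows. If $\si\in\Sigma_0$, then only $k=0$ occurs and there is nothing to
prove.

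In the rest of the proof all congruences are modulo $J^{d+1}N'$.

\emph{Step 2.} By (\ref{frob}), (\ref{rel}) and (\ref{strong}), for
$k<\ell_\si$ we have
$$h'F_\rho(\pa_kx_\si)=G\pa_k(h^*x_\si)\equiv Gh^*(\pa_kx_\si).$$
By Lemma \ref{indep} this gives $h'F_\rho\equiv Gh^*$. Combining this with
(\ref{weak}), and using that $E\in J$, we also get
\begin{equation}\label{gain}
E\cdot G\pa_k(h^*y)\equiv E\cdot h'F_\rho(\pa_ky)
\qquad(y\in\ph^*L,\ k\ge0).
\end{equation}

\emph{Step 3.} From now on the operators $\te$ on $L$ are those of
$\Phi(\rho)$, while the operators $\pa$ on $\ph^*L$ are still those of
$\rho$. The module $L$ is generated by $F_\rho(\ph^*L)$ and by the
$e_{\si,j}$ with $j\le s_\si$. We check that $h'$ is horizontal modulo
$J^{d+1}$ at each of these elements.

(a) Let $y\in\ph^*L$. For $k\ge1$, Step 2 and (\ref{div}) give
$$\te_k(h'F_\rho y)\equiv\te_k(Gh^*y)=E^kG\pa_k(h^*y)
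\equiv E^kh'F_\rho(\pa_ky)=h'\te_k(F_\rho y).$$
The case $k=0$ is trivial.

(b) Consider $e_\si$. For $k<\ell$ we have
$\te^{(s)}_k(h'e_\si)=h'\te^{(s)}_k(e_\si)$, by part 1 and the admissibility
of $\Phi(\rho)$. For $k\ge\ell$ we have $k>s$. So (\ref{top}), (\ref{gain})
and (\ref{new}) give
$$\te_k^{(s)}(h'e_\si)=E^{k-s}G\pa_k(h^*x_\si)
\equiv E^{k-s}h'F_\rho(\pa_kx_\si)=h'\te_k^{(s)}(e_\si).$$

(c) For $j\le s$ we have $e_{\si,j}=\te_j^{(s)}(e_\si)$ and, by part 1,
$h'e_{\si,j}=\te_j^{(s)}(h'e_\si)$. Apply (\ref{cocycle}) to the structures
$U^s\Phi(\rho)$ and $U^s\rho_{N'}$. We obtain
$$U^s\bigl(\rho_{N'}(h'e_{\si,j})-(h'\otimes1)\Phi(\rho)(e_{\si,j})\bigr)
=\sum_k\bigl(\te_k^{(s)}(h'e_\si)-h'\te_k^{(s)}(e_\si)\bigr)c_{jk}.$$
By (b) the right side lies in $J^{d+1}N'\otimes R$.
\end{proof}

\subsection{The proof of Theorem \ref{main}, part I}

A crystal structure on $L$ is determined by its values on the basis, that
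is, by a square matrix over $R$. The cocycle condition and admissibility
are $J$-adically closed conditions on this matrix. So the admissible
structures form a complete metric space. It is not empty: take a direct
sum of crystals given by Lemma \ref{block}.

Let $\rho$ and $\tilde\rho$ be admissible and congruent modulo $J^d$, where
$d\ge0$. Apply Lemma \ref{key} with
$$N=(L,\tilde\rho),\quad N'=(L,\Phi(\tilde\rho)),\quad G=F_{\tilde\rho},
\quad h=h'=\id.$$
Here (\ref{rel}) is the definition of $F_{\tilde\rho}$. We conclude that
$\Phi(\rho)\equiv\Phi(\tilde\rho)\bmod J^{d+1}$.

Thus $\Phi$ is a contraction, and it has a unique fixed point $\rho$. Then
$(L,\rho,F_\rho)$ is an $F$-crystal of height $\le r$ that satisfies
(\ref{struct}).

Conversely, let $(L,\rho,F)$ be as in the theorem. Applying $\te_k$ to
(\ref{struct}) we get $F(\pa_kx_\si)=E^{(s_\si-k)^+}e_{\si,k}$ for
$k<\ell_\si$. So $F=F_\rho$. Since $F$ is horizontal, $\rho=\Phi(\rho)$. This
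proves uniqueness.

\subsection{The proof of Theorem \ref{main}, part II}

Let $(M,F_M)$ be an $F$-crystal of height $\le r$ with generators $w_\tau$,
$\tau\in\Sigma_t$. We first define a linear map $f:L\to M$, and then choose
$z$.

There are elements $\xi_\tau\in\ph^*M$ with $F_M(\xi_\tau)=E^rw_\tau$. By
(\ref{twist}) and (\ref{div}) we have
$E^kF_M(\pa_k\xi_\tau)=E^r\te_k^{(r)}(w_\tau)$. Since $M$ has no $E$-torsion,
$F_M(\pa_k\xi_\tau)$ is uniquely divisible by $E^{(r-k)^+}$. We put
\begin{align*}
f(e_{\tau,k})&=E^{-(r-k)^+}F_M(\pa_k\xi_\tau)&&\text{for }\tau\in\Sigma_t,\\
f(e_{\si,k})&=0&&\text{for }\si\in\Sigma_j,\ 0<j<t,\\
f(e_\si)&=F_M(1\otimes f(y_\si))&&\text{for }\si\in\Sigma_0.
\end{align*}
The last line makes sense because $y_\si\in L_t$ and $t\ge1$.

We have $f(e_\tau)=w_\tau$, so $f(P)=M$ and $f^*(\ph^*P)=\ph^*M$. Hence we
can choose the structure constants $z_\si\in\ph^*P$ so that
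$$f^*(x_\tau)=\xi_\tau\quad(\tau\in\Sigma_t),\qquad
f^*(x_\si)=0\quad(\si\in\Sigma_j,\ 0<j<t).$$
With this choice, (\ref{rel}) holds for $N=N'=M$, $G=F_M$ and $h=h'=f$.
Indeed, it amounts to the three lines defining $f$.

Let $L(z)=(L,\rho,F_\rho)$, so that $\Phi(\rho)=\rho$. By part 1 of Lemma
\ref{key} the map $f$ respects strings. It is trivially horizontal modulo
$J^0$. By part 2 and induction, for every $d$ it is horizontal modulo $J^d$
and satisfies $fF_\rho\equiv F_Mf^*\bmod J^dM$. Since $\bigcap_dJ^dM=0$,
the surjection $f$ is a morphism of $F$-crystals.

\subsection{Proof of Theorem A}

We may assume that $m\ge1$. Take the surjection $L=L(z)\to M$ just
constructed; $L$ has rank $m(t+1)p^t$. Let $L'$ be its kernel. It is a
crystal, since $R$ is flat over $\gs$.

The ring $\gs$ is regular local of dimension $2$, and $E$ is a non-zero
divisor on $M$. So $M$ has projective dimension at most $1$, and $L'$ is
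free. Since $F_M$ is injective, the snake lemma shows that $\cok F_{L'}$
embeds into $\cok F_L$. Hence $L'$ has height $\le r$.

\section{Classification of torsion crystalline representations}

\subsection{The \'etale realization: reminder}

We map $\gs$ to $A_{\inf}\subset W(C^\flat)$ using a compatible system of
$p$-power roots of the uniformizer. Let $N$ be a crystal with a horizontal
map $F:\ph^*N\to N$ that becomes bijective after inverting $E$. The group
$G_K$ acts on the prism $A_{\inf}$ over $\ok$. So the descent datum gives a
semilinear action of $G_K$ on $N\otimes A_{\inf}$. We put
$$T(N)=(N\otimes_\gs W(C^\flat))^{\ph=1}.$$

By Fontaine's theory of \'etale $\ph$-modules \cite{fo},
$T(N)\otimes_{\z_p}W(C^\flat)=N\otimes_\gs W(C^\flat)$. In particular, $T$ is
exact. If $N$ is killed by a power of $p$, then the length of $T(N)$ equals
the length of $N[1/u]$ over $\gs[1/u]$. Hence $T$ is faithful on torsion
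$F$-crystals.

\begin{theo}\label{bs}
$T$ is an equivalence between free $F$-crystals of height $\le r$ and
$G_K$-stable lattices in crystalline representations with weights in
$[0,r]$.
\end{theo}

This is \cite[Theorem 1.2]{bs2}. For the relation between the height and
the weights see \cite{ki} and \cite[Theorem 4.1.10]{dl}.

\subsection{Torsion $F$-crystals; maximal objects}

\begin{lem}\label{tors}
1. Let $N$ be a crystal killed by a power of $p$, and let $F:\ph^*N\to N$
be a horizontal map whose cokernel is killed by $E^r$. Then
$\overline N=N/N[u^\infty]$ is a torsion $F$-crystal of height $\le r$, and
$T(\overline N)=T(N)$.

2. A torsion $F$-crystal $M$ is generated over $\gs$ by $\len T(M)$
elements.

3. Every torsion $F$-crystal of height $\le r$ embeds into a maximal one
with the same \'etale realization.
\end{lem}
\begin{proof}
1. On modules killed by a power of $p$, inverting $E$ is the same as
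inverting $u$. The module $N[u^\infty]$ is the $J$-power torsion of $N$. It
is a subcrystal, because $R$ is flat and $p_2(J)R=JR$. It is stable under
$F$, because $\ph^*$ preserves finiteness of length.

The map $F[1/u]$ is a surjection between $\gs[1/u]$-modules of the same
finite length, so it is bijective. Since $\ph^*\overline N$ has no
$u$-torsion, $F$ is injective on it. The equality $T(\overline N)=T(N)$ is
clear.

2. Each $M[p^j]/M[p^{j-1}]$ embeds into $M[p]$, so it is free over
$\gs/p\gs$. The sum of the ranks is $\len T(M)$.

3. Let $M\to M'$ be a morphism of torsion $F$-crystals of height $\le r$
whose realization is bijective. Then it is injective, and its cokernel $Q$
has finite length. By the snake lemma the kernel of $\ph^*Q\to Q$ embeds
into $\cok F_M$. As $\len\ph^*Q=p\len Q$, we get
$$(p-1)\len Q\le\len\cok F_M<\infty.$$
If $M'$ is chosen with $\len Q$ as large as possible, then $M'$ is maximal.
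\end{proof}

Maximal objects go back to Raynaud \cite{ra}. For Breuil--Kisin modules they
were studied in \cite{cl1}.

\subsection{Proof of Theorem B}

I (1) $\implies$ (2). Let $V=\Lambda/\Lambda'$ be killed by $p^n$. By Theorem
\ref{bs} the inclusion $\Lambda'\subset\Lambda$ comes from a morphism
$L'\to L$ of free $F$-crystals of height $\le r$. Multiplication by $p^n$ on
$L$ factors through this morphism. Apply part 1 of Lemma \ref{tors} to its
cokernel.

(2) $\implies$ (3). By part 2 of Lemma \ref{tors}, $M$ has $m$ generators.
Let $L\to M$ be the surjection of Theorem A. Then $T(L)\to V$ is surjective,
and $T(L)$ is a lattice of the required kind by Theorem \ref{bs}.

(3) $\implies$ (1) is clear.

II The functor is faithful. It is essentially surjective by part I and part
3 of Lemma \ref{tors}. It remains to prove that it is full.

Let $M_1$, $M_2$ be maximal, and let $\alpha:T(M_1)\to T(M_2)$ be
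$G_K$-equivariant. By Theorem A there is a surjection $L\to M_1\oplus M_2$
with $L$ free of height $\le r$. The preimage in $T(L)$ of the graph of
$-\alpha$ is a stable lattice. By Theorem \ref{bs} it comes from a morphism
$L'\to L$.

Let $N$ be the cokernel of $L'\to M_1\oplus M_2$. Then $T(\overline N)$ is the
quotient of $T(M_1)\oplus T(M_2)$ by the graph of $-\alpha$. Hence
$M_2\to\overline N$ has bijective realization. Since $M_2$ is maximal, this
map is an isomorphism. The composite $M_1\to\overline N\cong M_2$ has
realization $\alpha$.

\section{Torsion \'etale cohomology}

\subsection{Prismatic cohomology: reminder}

Let $\gx$ be a smooth proper $p$-adic formal scheme over $\ok$, and let
$n\ge1$. For a bounded prism $(B,I)$ over $\ok$ we denote by $D(B)$ the
derived reduction modulo $p^n$ of the prismatic cohomology of $\gx_{B/I}$
relative to $B$.

\begin{pr}\label{prism}
1. $D(B)$ is a perfect complex over $B$ with a Frobenius
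$F:\ph^*D(B)\to D(B)$. Both commute with base change along maps of prisms
over $\ok$.

2. There is a natural, hence $G_K$-equivariant, isomorphism
$$R\Gamma_{\text{\'et}}(\gx_C,\z/p^n\z)\cong\bigl(D(A_{\inf})[1/E]\bigr)^{\ph=1},$$
where the fixed points are taken in the derived sense.

3. The cokernel of $F:\ph^*H^i(D(\gs))\to H^i(D(\gs))$ is killed by $E^i$.
\end{pr}

Parts 1 and 2 are contained in \cite[Theorem 1.8]{bs1}. For part 3 see
\cite[\S7]{ll}; we recall the reason. Frobenius identifies the pull-back of
the prismatic complex $\Delta$ of $\gx$ with $L\eta_E\Delta$
(see \cite[Theorem 15.3]{bs1}). The cohomology sheaves of $\Delta/E$ have no
$p$-torsion, so $L\eta_E$ commutes here with reduction modulo $p^n$.
Finally, multiplication by $E^i$ on $\tau^{\le i}(\Delta/p^n)$ factors through
$\tau^{\le i}L\eta_E(\Delta/p^n)$ (see \cite[Lemma 6.9]{bms}).

\subsection{Proof of Theorem C}

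Put $N=H^i(D(\gs))$. The coproducts of two and of three copies of $\gs$ are
flat over each copy. So part 1 of Proposition \ref{prism} makes $N$ a
crystal, and $F$ is horizontal. By part 3 and Lemma \ref{tors},
$\overline N$ is a torsion $F$-crystal of height $\le i$.

The ring $W(C^\flat)$ is flat over $\gs$, and $\ph-1$ is surjective on each
$H^j(D(\gs))\otimes W(C^\flat)$. Hence parts 1 and 2 give an isomorphism
$$H^i_{\text{\'et}}(\gx_C,\z/p^n\z)\cong T(N)=T(\overline N).$$
It is equivariant, since both actions come from the action of $G_K$ on the
prism $A_{\inf}$. Now apply part I of Theorem B with $r=i$.

\begin{rema}
1. The torsion subgroup of $H^{i+1}_{\text{\'et}}(\gx_C,\z_p)$ is a quotient of
$H^i_{\text{\'et}}(\gx_C,\z/p^n\z)$ for large $n$. So it is torsion crystalline
with weights in $[0,i]$.

2. Our theorems present a torsion module as a quotient of a lattice of
larger rank. They do not assert that it has a crystalline lift of the same
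rank. We also do not claim that the rank $m(t+1)p^t$ is the least possible.

3. The semistable analogue of Theorem A is not proved here. Lemmas
\ref{merge} and \ref{key} use that, modulo $u$, Frobenius multiplies the
order of vanishing in $v$ by $p$. For logarithmic crystals the natural
coordinate is $\log(v/u)$, and Frobenius preserves its order of vanishing.
\end{rema}

\begin{thebibliography}{99}

\bibitem{bbm} P. Berthelot, L. Breen, W. Messing, Th\'eorie de Dieudonn\'e
cristalline II, Lecture Notes in Math. 930, Springer, 1982.

\bibitem{bms} B. Bhatt, M. Morrow, P. Scholze, Integral $p$-adic Hodge
theory, Publ. Math. IH\'ES 128 (2018).

\bibitem{bs1} B. Bhatt, P. Scholze, Prisms and prismatic cohomology, Ann. of
Math. 196 (2022).

\bibitem{bs2} B. Bhatt, P. Scholze, Prismatic $F$-crystals and crystalline
Galois representations, Camb. J. Math. 11 (2023); arXiv:2106.14735.

\bibitem{bo} M.V. Bondarko, Finite flat commutative group schemes over
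complete discrete valuation rings II: classification, tangent spaces, and
semistable reduction of Abelian varieties, arXiv preprint, December 2004.

\bibitem{br} C. Breuil, Groupes $p$-divisibles, groupes finis et modules
filtr\'es, Ann. of Math. 152 (2000).

\bibitem{cl1} X. Caruso, T. Liu, Quasi-semi-stable representations, Bull.
Soc. Math. France 137 (2009).

\bibitem{cl2} X. Caruso, T. Liu, Some bounds for ramification of
$p^n$-torsion semi-stable representations, J. Algebra 325 (2011);
arXiv:0805.4227.

\bibitem{co} P. \v{C}oupek, Crystalline condition for $A_{\inf}$-cohomology
and ramification bounds, arXiv:2108.03833.

\bibitem{dl} H. Du, T. Liu, A prismatic approach to $(\ph,\hat G)$-modules
and $F$-crystals, arXiv:2107.12240.

\bibitem{eg} M. Emerton, T. Gee, $p$-adic Hodge-theoretic properties of
\'etale cohomology with mod $p$ coefficients, and the cohomology of Shimura
varieties, Algebra Number Theory 9 (2015); arXiv:1203.4963.

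\bibitem{fo} J.-M. Fontaine, Repr\'esentations $p$-adiques des corps locaux I,
The Grothendieck Festschrift II, Progr. Math. 87, Birkh\"auser, 1990.

\bibitem{fl} J.-M. Fontaine, G. Laffaille, Construction de repr\'esentations
$p$-adiques, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{fm} J.-M. Fontaine, W. Messing, $p$-adic periods and $p$-adic
\'etale cohomology, Contemp. Math. 67 (1987).

\bibitem{ha} M. Hazewinkel, Formal groups and applications, Academic Press,
1978.

\bibitem{ki} M. Kisin, Crystalline representations and $F$-crystals,
Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.

\bibitem{ll} S. Li, T. Liu, Comparison of prismatic cohomology and derived
de Rham cohomology, arXiv:2012.14064.

\bibitem{li} T. Liu, Torsion $p$-adic Galois representations and a
conjecture of Fontaine, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem{mi} Y. Min, Prismatic construction of crystalline deformation rings
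up to $p$-power torsion, arXiv:2611.33029.

\bibitem{ra} M. Raynaud, Sch\'emas en groupes de type $(p,\dots,p)$, Bull.
Soc. Math. France 102 (1974).

\end{thebibliography}
\end{document}
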